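\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\Lg}{{}^L\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\Hom}{Hom}
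\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}

\title{The $C_2$-Cofinite Quotients of Principal $W$-Algebras\\ and Logarithmic Minimal Models of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cW^k(\g)$ be the universal principal $W$-algebra of a simple Lie algebra $\g$, at a level where its simple quotient is a rational minimal model. We determine all $C_2$-cofinite quotients of $\cW^k(\g)$. There is a largest one, $\cM_{p,q}(\g)$, and it is governed by the nilpotent orbits of the Langlands dual Lie algebra that lie in the closure of no non-distinguished orbit. If $m$ is the number of these orbits, then $\cM_{p,q}(\g)$ has length at least $m$ and has modules on which $L_0$ has Jordan blocks of size at least $m$. For the Virasoro algebra $m=1$, and a $C_2$-cofinite logarithmic model is obtained only by passing to an extension such as the triplet algebra $W_{p,q}$. But $m\geq 2$ for all $\g$ not of type $A$ or $C$, and $m$ is unbounded. Thus in these types, $C_2$-cofinite logarithmic minimal models exist without any extension. We also find all of their simple modules with integral highest weight, and show that their modules form a Serre subcategory of $\cW^k(\g)$-modules which has enough projective objects and is a non-rigid ribbon Grothendieck--Verdier category.
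\end{abstract}

\section{Introduction}

The minimal series principal $W$-algebras of Frenkel, Kac, and Wakimoto \cite{FKW} are rational and $C_2$-cofinite vertex operator algebras (VOAs) \cite{Ar-C2,Ar-rat}, attached to a simple Lie algebra $\g$ and two coprime integers $p$, $q$. For $\g=\mathfrak{sl}_2$ they are the Virasoro minimal models. These have a logarithmic counterpart, the triplet algebra $W_{p,q}$ \cite{FGST}, which is $C_2$-cofinite and non-simple and has the minimal model as its simple quotient. This paper concerns logarithmic counterparts in higher rank. Our main result is a classification of all $C_2$-cofinite quotients of the universal $W$-algebra $\cW^k(\g)$ at minimal model levels. It shows that in most types, some of these quotients are already logarithmic.

We begin with what is known in rank one. The universal Virasoro VOA $V_{c_{p,q}}$ has length two, and its only $C_2$-cofinite quotient is the simple one. The triplet algebra is an infinite extension of $V_{c_{p,q}}$, and its $C_2$-cofiniteness was proved in \cite{AM,TW} using screening operators. McRae and Sopin \cite{MS} reconstructed $W_{p,q}$ from the tensor category of Virasoro modules and showed that $V_{c_{p,q}}$ is the fixed-point subalgebra of its automorphism group $\mathrm{PSL}_2(\C)$. They proposed that a logarithmic minimal model should be built from a subcategory of Virasoro modules which is a ribbon Grothendieck--Verdier category with enough projective objects. They also asked how far their construction extends to other $W$-algebras. The usual candidates in higher rank are again infinite extensions with a Lie group of automorphisms, in the manner of Feigin and Tipunin \cite{FT}.

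A different source of $C_2$-cofinite VOAs is Drinfeld--Sokolov reduction at non-admissible levels \cite{ArM}. Shan, Yan, and Zhao \cite{SYZ1,SYZ2} conjectured that associated varieties and modules of simple affine VOAs are controlled by Kazhdan--Lusztig cells, with finiteness corresponding to distinguished nilpotent orbits. Recent results in this direction include the classification of quasi-lisse simple affine VOAs \cite{ADS}, a $C_2$-cofinite non-rational simple principal $W$-algebra of type $D_4$ \cite{AV}, and the non-rationality of minimal $W$-algebras of type $D$ \cite{ACKLS}. At minimal model levels the simple quotient of $\cW^k(\g)$ is rational, so logarithmic quotients can only be found among the non-simple ones.

We now describe our results. Write $k+h^\vee=p/q$. By Feigin--Frenkel duality we may assume that $q$ is prime to the lacing number of $\g$. The composition factors of $\cW^k(\g)$ are then modules $\bL_w$ indexed by elements $w$ of the affine Weyl group, whose two-sided cells correspond to nilpotent orbits in the Langlands dual $\Lg$. Call an orbit \emph{strongly distinguished} if every orbit containing it in its closure is distinguished. These orbits are listed in Table~\ref{tab}. Theorem~\ref{thm:main} says that \emph{a quotient of $\cW^k(\g)$ is $C_2$-cofinite if and only if all of its composition factors belong to strongly distinguished orbits}. In particular there is a largest $C_2$-cofinite quotient $\cM_{p,q}(\g)$.

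\begin{table}[ht]
\centering
\begin{tabular}{lll}
$\g$ & strongly distinguished orbits in $\Lg$ & number $m$\\ \hline
$A_n$, $C_n$ & the regular orbit & $1$\\
$B_n$, $n\geq 3$ & $(2n-2j,2j)$, \ $0\leq j<n/2$ & $\lceil n/2\rceil$\\
$D_n$, $n\geq 4$ & $(2n-2j-1,2j+1)$, \ $0\leq j\leq n/2-1$ & $\lfloor n/2\rfloor$\\
$G_2$ & $G_2$, $G_2(a_1)$ & $2$\\
$F_4$ & $F_4$, $F_4(a_1)$, $F_4(a_2)$ & $3$\\
$E_6$ & $E_6$, $E_6(a_1)$ & $2$\\
$E_7$ & $E_7$, $E_7(a_1)$, $E_7(a_2)$, $E_7(a_3)$ & $4$\\
$E_8$ & $E_8$, $E_8(a_1)$, $E_8(a_2)$, $E_8(a_3)$, $E_8(a_4)$ & $5$
\end{tabular}
\caption{The orbits that contribute to $\cM_{p,q}(\g)$.}\label{tab}
\end{table}

Each of the $m$ orbits contributes a composition factor to $\cM_{p,q}(\g)$ (Theorem~\ref{thm:length}), and $L_0$ has Jordan blocks of size at least $m$ on some $\cM_{p,q}(\g)$-module (Theorem~\ref{thm:log}). Thus the behavior of the Virasoro algebra persists only in types $A$ and $C$. In all other types, $\cM_{p,q}(\g)$ is a non-simple $C_2$-cofinite logarithmic VOA, strongly generated by the usual $\operatorname{rank}\g$ fields, whose simple quotient is the minimal model. Its module category has the properties that \cite{MS} asks of a logarithmic minimal model, and is moreover finite (Corollary~\ref{cor:category}). The examples include a VOA of central charge $0$ strongly generated by two fields of weights $2$ and $6$, and VOAs of central charge $0$ whose modules have arbitrarily large Jordan blocks.

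In Section~\ref{sec:modules}, we show that every ideal of $\cW^k(\g)$ is the reduction of an ideal of the universal affine VOA. In Section~\ref{sec:ann}, we prove that the annihilator of $\bL_w$ grows as $w$ descends in the two-sided cell order. The model here is the theory of primitive ideals of Joseph and Vogan (see \cite{Ja}), and the use of twisting functors to produce modules for a quotient VOA follows Arakawa \cite{Ar-O}. Twisting functors give only the left order; we get the right order from Feigin--Frenkel duality. Since a $C_2$-cofinite VOA has finitely many simple modules, this proves one half of the classification.

The other half uses no singular vector formulas. In Section~\ref{sec:Levi}, we shift the parabolic Miura map so that its image becomes dense, in analogy with the restriction functors of \cite{BE}. It follows that a quotient which is not $C_2$-cofinite has a further quotient whose character has the same exponential growth as a minimal model tensored with a Heisenberg VOA. The Heisenberg factor forces a positive power of $t$ in front of the exponential $e^{b/t}$. In Section~\ref{sec:main}, we show by Poisson summation that such a power cannot occur for characters attached to strongly distinguished orbits. Finally, in Section~\ref{sec:log}, we use translation functors to study the modules of $\cM_{p,q}(\g)$.

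\section{Highest weight modules at minimal model levels}\label{sec:modules}

Let $\g$ be a simple Lie algebra of rank $\ell$, with Cartan subalgebra $\h$, Weyl group $W$, Coxeter number $h$, dual Coxeter number $h^\vee$, and lacing number $r$. We identify $\h$ with $\h^*$ so that long roots have square length $2$. The root, coroot, weight, and coweight lattices are $Q$, $Q^\vee$, $P$, and $P^\vee$; thus $rQ\subseteq Q^\vee\subseteq Q$. We fix a level $k$ such that
\begin{equation}\label{eq:level}
\kappa:=k+h^\vee=p/q,\qquad p\geq h^\vee,\qquad q\geq h,\qquad \gcd(rp,q)=1,
\end{equation}
and write $V^k$ for the universal affine VOA and $\cW=\cW^k(\g)$ for the universal principal $W$-algebra. Feigin--Frenkel duality \cite{FF,AFO} identifies $\cW$ with $\cW^{\check k}(\Lg)$, where the shifted level of $\check k$ is $q/(rp)$. Up to this duality, \eqref{eq:level} covers all minimal model levels (see \cite[Section~1]{Ar-rat}).

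The Zhu algebra of $\cW$ is the center $Z(\g)$ of $U(\g)$ \cite{Ar-rep}. For $\gamma\in\h/W$, let $\bM(\gamma)$ and $\bL(\gamma)$ be the Verma and simple $\cW$-modules for the central character of the highest weight $\gamma-\rho$. If $c$ is the central charge and $\eta$ is the Dedekind function, then
\begin{equation}\label{eq:Verma}
\tr_{\bM(\gamma)}e^{-t(L_0-c/24)}=\eta(it/2\pi)^{-\ell}\,e^{-t(\gamma,\gamma)/2\kappa}.
\end{equation}
A \emph{composition factor} means a simple subquotient, and we write $[X:L]$ for its multiplicity. Ideals of $V^k$ and of $\cW$ are the same as submodules.

The affine Weyl group $W_a=W\ltimes Q^\vee$ acts on $\h_{\mathbb R}$. Let $A$ be its open fundamental alcove and $s_0,s_1,\dots,s_\ell$ its simple reflections. By \eqref{eq:level}, the points $a_0=\rho/p$ and $b_0=\rho^\vee/q$ lie in $A$. For $w\in W_a$, set
\[
\bM_w=\bM\bigl(p(wa_0-b_0)\bigr),\qquad \bL_w=\bL\bigl(p(wa_0-b_0)\bigr).
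\]
Then $\bL_e$ is the minimal model.

\begin{Lemma}\label{lem:distinct}
The modules $\bL_w$, $w\in W_a$, are pairwise non-isomorphic.
\end{Lemma}
\begin{proof}
Suppose $\sigma(wa_0-b_0)=w'a_0-b_0$ with $\sigma\in W$. Then $\sigma b_0-b_0=\sigma wa_0-w'a_0$ lies in $\frac1qQ^\vee\cap\frac1{rp}Q^\vee=Q^\vee$. Points of $A$ have trivial stabilizer in $W_a$, so $\sigma=1$ and then $w=w'$.
\end{proof}

Let $C_w\in\Z[W_a]$ be the Kazhdan--Lusztig basis specialized at $1$, normalized so that $C_s=1+s$. Let $\leq_L$ be the preorder generated by setting $y\leq_L w$ when $C_w$ occurs in $sC_y$ for a simple reflection $s$. Define $\leq_R$ similarly, and let $\leq_{LR}$ be generated by both. Thus the identity $e$ is the \emph{smallest} element.

We write $M(\mu)$ and $L(\mu)$ for Verma and simple modules of the affine Kac--Moody algebra $\gh$, and $\bar\mu$ for the finite part of $\mu$. The integral roots of $k\Lambda_0$ are $\alpha+nq\delta$, for $\alpha$ a root of $\g$ and $n\in\Z$. They correspond to the affine functions $x\mapsto(\alpha,x)+n$, and this identifies the integral Weyl group with the Coxeter group $W_a$. For $a\in\overline A\cap\frac1pP$, let $\lambda_a$ be a weight of level $k$ with $\bar\lambda_a+\rho=pa$. It has the same integral roots, and $\overline{w\cdot\lambda_a}+\rho=p\,wa$. We take $\lambda_{a_0}=k\Lambda_0$.

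Let $\cO_0$ be the block of category $\cO$ containing $V^k$, and write $M_w=M(w\cdot k\Lambda_0)$ and $L_w=L(w\cdot k\Lambda_0)$. Let $H$ be the Drinfeld--Sokolov reduction functor, so that $H(V^k)=\cW$. We use the following known results.

\begin{Theorem}\label{thm:known}
\begin{enumerate}
\item[$(1)$] {\rm\cite{KT,Fi}} Each $L_w$ has a projective cover $\sP_w$ in $\cO_0$ with a finite Verma flag. We have $(\sP_w:M_y)=[M_y:L_w]$ and $\sum_y(\sP_w:M_y)\,y=C_w$.
\item[$(2)$] {\rm\cite[Sections 7 and 8]{Ar-rep}} The functor $H$ is exact on $\cO_0$. It sends $M_w$ to $\bM_w$, sends $L_w$ to $\bL_w$, and sends the dual Verma module $M_w^*$ to the dual Verma module with socle $\bL_w$.
\end{enumerate}
\end{Theorem}

The hypothesis required in (2) is that translation by $-\rho^\vee$ keep all positive integral roots positive, and this holds because $b_0\in A$. In particular, $H$ is faithful on $\cO_0$. Only finitely many $\bL_w$ have lowest conformal weight below a given bound, so all composition factors of $H(X)$, $X\in\cO_0$, are among the $\bL_w$, and $[H(X):\bL_w]=[X:L_w]$.

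Define functions $n_w$ on $W_a$ by $\ch L_w=\sum_y n_w(y)\ch M_y$, and extend them linearly to $\Z[W_a]$. Part (1) says that $n_w(C_z)=\delta_{w,z}$. So for a simple reflection $s$, the translate $(sn_w)(y)=n_w(sy)$ satisfies
\begin{equation}\label{eq:translate}
sn_w=\sum_{z}n_w(sC_z)\,n_z ,
\end{equation}
where $n_w(sC_z)$ is the coefficient of $C_w$ in $sC_z$.

\begin{Proposition}\label{prop:ideals}
Every ideal of $\cW$ has the form $H(I)$ for an ideal $I$ of $V^k$.
\end{Proposition}
\begin{proof}
We first show that $\dim\Hom(H(\sP_w),\bL_y)=\delta_{w,y}$. By Lemma~\ref{lem:distinct}, the space $\Hom(\bM_z,H(M_y^*))$ has dimension $\delta_{z,y}$. Using the Verma flag of $H(\sP_w)$, we get
\[
\dim\Hom\bigl(H(\sP_w),H(M_y^*)\bigr)\leq(\sP_w:M_y)=\dim\Hom(\sP_w,M_y^*).
\]
Since $H$ is faithful, every map $H(\sP_w)\to H(M_y^*)$ is $H(f)$ for a unique $f$. Its image lies in $\bL_y$ exactly when the image of $f$ lies in $L_y$. This proves the claim. As $H(\sP_w)$ is finitely generated, all of its non-zero quotients surject onto $\bL_w$. Therefore $\dim\Hom(H(\sP_w),X)\leq[X:\bL_w]$ for every subquotient $X$ of $\cW$.

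Now let $J$ be an ideal of $\cW$, and let $E_w$ be the kernel of the map $\Hom(\sP_w,V^k)\to\Hom(H(\sP_w),\cW/J)$. Then
\[
\dim E_w\geq[V^k:L_w]-[\cW/J:\bL_w]=[J:\bL_w].
\]
Let $I$ be the sum of the images of all maps in all $E_w$. Then $H(I)\subseteq J$, and $[H(I):\bL_w]=\dim\Hom(\sP_w,I)\geq[J:\bL_w]$ for all $w$. So $H(I)=J$.
\end{proof}

The next statement is a consequence of \cite{Ar-rat}.

\begin{Proposition}\label{prop:Zhu}
Let $I$ be an ideal of $V^k$, and let $\mu$ be a weight of level $k$ such that $(\bar\mu+\rho,\alpha^\vee)\notin\Z_{>0}$ for all positive roots $\alpha$ of $\g$. Then $I$ annihilates $L(\mu)$ if and only if $H(I)$ annihilates $\bL(\bar\mu+\rho)$.
\end{Proposition}
\begin{proof}
Put $U=U(\g)$, let $U/\bar I$ be the Zhu algebra of $V^k/I$, and let $\mathfrak m\subset Z(\g)$ be the kernel of the central character of $\bar\mu$. The top level of $L(\mu)$ is a simple Verma module for $\g$, whose annihilator is $U\mathfrak m$ by Duflo's theorem. So $I$ annihilates $L(\mu)$ if and only if $\bar I\subseteq U\mathfrak m$.

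By \cite[Sections 3 and 8]{Ar-rat}, the Zhu algebra of $\cW/H(I)$ is $H_f(U/\bar I)$. Here $H_f$ is an exact functor on Harish-Chandra bimodules with $H_f(U)=Z(\g)$, which intersects associated varieties with the principal Slodowy slice. Hence $H(I)$ annihilates $\bL(\bar\mu+\rho)$ if and only if the associated variety of $U/(\bar I+U\mathfrak m)$ contains a regular nilpotent element. The associated graded algebra of $U/U\mathfrak m$ is the coordinate ring of the nilpotent cone, which is a domain. So this also happens if and only if $\bar I\subseteq U\mathfrak m$.
\end{proof}

The results on $\gh$ in this section and the next apply equally to $(\Lg,\check k)$. We realize the roots of $\Lg$ as the coroots in $\h$. The integral roots at level $\check k$ are $\alpha^\vee+np\delta$ for $\alpha$ long and $\alpha^\vee+nrp\delta$ for $\alpha$ short. So the integral Weyl group is again $W_a$, with the same alcove, and the roles of $(p,P,a_0)$ and $(q,P^\vee,b_0)$ are exchanged. The duality rescales the Heisenberg fields of the Miura map, and sends the label $\gamma$ to $-\gamma/\kappa$ (see \cite{AF}). Thus for $a\in\frac1pP$ and $b\in\frac1qP^\vee$,
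\begin{equation}\label{eq:dual}
\bL\bigl(p(wa-b)\bigr)\ \text{ has the label }\ q(w^{-1}b-a)\ \text{ as a module for }\cW^{\check k}(\Lg).
\end{equation}

\section{Annihilators and Kazhdan--Lusztig cells}\label{sec:ann}

Let $\widehat W$ and $\widetilde W$ be the Weyl group and extended Weyl group of $\gh$. We denote the reflection in a simple root $\alpha_i$ of $\gh$ by $r_i$, to distinguish it from the generators of the integral Weyl group. For a module $X$ in category $\cO$, define $n_X$ by $\ch X=\sum_\mu n_X(\mu)\ch M(\mu)$. The group $\widehat W$ acts on such functions through the dot action. The following construction is the twisting functor, written in terms of Mathieu's localization \cite{Ma}.

\begin{Lemma}\label{lem:twist}
Suppose that an ideal $I$ of $V^k$ annihilates $L=L(\mu)$, and that the Chevalley generator $f=f_i$ is not locally nilpotent on $L$. Then there is a module $T$ in category $\cO$, annihilated by $I$, such that $n_T=r_in_L$ and $L(r_i\cdot\mu)$ is a composition factor of $T$.
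\end{Lemma}
\begin{proof}
Since $L$ is simple, $f$ is injective on $L$. Let $T$ be the twist of $L[f^{-1}]/L$ by the automorphism $\exp(\ad e_i)\exp(-\ad f_i)\exp(\ad e_i)$ of $\gh$.

Let $\mathfrak u^-$ be the opposite nilradical of the minimal parabolic subalgebra attached to $\alpha=\alpha_i$. Grade $L$ by height in the other simple roots. Each graded piece is a quotient of a finite-dimensional $\mathfrak{sl}_2$-module tensored with a Verma module, so it is free of finite rank over $\C[f]$. Put $Y=\ch(L/fL)$. Then
\[
\ch L=\frac{Y}{1-e^{-\alpha}},\qquad \ch T=\frac{e^{-\alpha}\,r_i(Y)}{1-e^{-\alpha}}.
\]
The weights in $Y$ are sums of $\mu$ and weights of $U(\mathfrak u^-)$, and the latter form an $r_i$-stable set. Hence $T$ is in category $\cO$ and has highest weight $r_i\cdot\mu$. The Weyl--Kac denominator is $e^{\widehat\rho}(1-e^{-\alpha})$ times an $r_i$-invariant series, so $n_T=r_in_L$.

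For $x\in\g$ and $u\in I$, we have $[x_{(j)},u_{(n)}]=\sum_{l\geq0}\binom jl(x_{(l)}u)_{(j+n-l)}$. So the span of the modes of $I$ is stable under $\ad e_i$ and $\ad f_i$. Both act locally nilpotently on it, since they shift the $\h$-weight of $u$ by a fixed root and do not raise its conformal weight. For $v$ in the smooth module $L[f^{-1}]$ and $N\gg0$, it follows that
\[
f^Nu_{(n)}v=\sum_j\binom Nj(\ad f)^j(u_{(n)})\,f^{N-j}v=0 .
\]
Thus $I$ annihilates $L[f^{-1}]$. The twisting automorphism preserves the span of the modes of $I$, so $I$ annihilates $T$ as well.
\end{proof}

\begin{Lemma}\label{lem:left}
\begin{enumerate}
\item[$(1)$] If $\tau\in\widetilde W$ sends all positive integral roots of $\mu$ to positive roots, then $L(\mu)$ and $L(\tau\cdot\mu)$ have the same annihilator in $V^k$.
\item[$(2)$] If $y\leq_Lw$, then $\Ann L_w\subseteq\Ann L_y$.
\end{enumerate}
\end{Lemma}
\begin{proof}
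(1) Write $\tau$ as a reduced word followed by an element of length zero. Each reflection in the word is in a simple root which is not integral for the weight to which it is applied. So Lemma~\ref{lem:twist} applies at each step, in both directions. An element of length zero acts by a spectral flow composed with a lift of an element of $W$, and these operations preserve the modules of any quotient of $V^k$ \cite{Li-flow}.

(2) Let $I=\Ann L_w$ and $\Omega=\widehat W\cdot k\Lambda_0$. Since $\kappa$ is positive and rational, each element of $\Omega$ lies below only finitely many others. Hence every function on $\Omega$ is uniquely a sum $\sum_{\mu\in\Omega}c_\mu n_{L(\mu)}$, and each $c_\mu$ depends on finitely many values of the function. Let $\mathcal N$ be the space of functions such that $c_\mu=0$ unless $I$ annihilates $L(\mu)$. It is closed under pointwise limits.

Suppose $I$ annihilates $L(\mu)$. If $f_i$ is locally nilpotent on $L(\mu)$, then $r_in_{L(\mu)}=-n_{L(\mu)}$. Otherwise $r_in_{L(\mu)}\in\mathcal N$ by Lemma~\ref{lem:twist}. So $\mathcal N$ is stable under $\widehat W$, and in particular under its subgroup $W_a$. By \eqref{eq:translate}, if $n_{w'}\in\mathcal N$ and $C_{w'}$ occurs in $sC_z$, then $n_z\in\mathcal N$. Therefore $n_y\in\mathcal N$ for all $y\leq_Lw$.
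\end{proof}

For $a\in\overline A$, let $W^a\subset W_a$ denote its stabilizer, a finite parabolic subgroup. We call a highest weight \emph{integral} if it lies in $P+\kappa P^\vee$. Every integral weight is $W$-conjugate to one of the form
\begin{equation}\label{eq:Kac}
p(wa-b),\qquad a\in\overline A\cap\tfrac1pP,\quad b\in\overline A\cap\tfrac1qP^\vee,\quad w\text{ longest in }W^bwW^a .
\end{equation}
For $\g=\mathfrak{sl}_2$, the integral weights form the extended Kac table.

\begin{Theorem}\label{thm:ann}
\begin{enumerate}
\item[$(1)$] If $y\leq_{LR}w$, then $\Ann\bL_w\subseteq\Ann\bL_y$.
\item[$(2)$] For $a$, $b$, $w$ as in \eqref{eq:Kac}, $\Ann\bL(p(wa-b))=\Ann\bL_w$.
\end{enumerate}
\end{Theorem}
\begin{proof}
We claim that if $w$ is longest in $W^bw$, then for each ideal $I$ of $V^k$,
\begin{equation}\label{eq:claim}
H(I)\text{ annihilates }\bL\bigl(p(wa-b)\bigr)\iff I\text{ annihilates }L(w\cdot\lambda_a).
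\end{equation}
Let $\alpha+nq\delta$ be a positive integral root, and put $\varphi(x)=(\alpha,x)+n$. Translation by $-qb\in P^\vee$ sends this root to $\alpha+q\varphi(b)\delta$, and $\varphi(b)\geq0$. If $\varphi(b)=0$, then $(\alpha,b_0-b)=\varphi(b_0)>0$. So if we choose $\sigma\in W$ with $\sigma(b_0-b)$ dominant, then $\tau=\sigma t_{-qb}$ sends all positive integral roots to positive roots.

The weight $\mu=\tau\cdot(w\cdot\lambda_a)$ has $\bar\mu+\rho=p\,\sigma(wa-b)$. Its positive integral finite roots are the $\sigma\alpha$ with $\varphi(b)=0$, and for these $(\bar\mu+\rho,\sigma\alpha)=p\,\varphi(wa)$. This is non-positive because $w$ is longest in $W^bw$. Now \eqref{eq:claim} follows from Proposition~\ref{prop:Zhu} and Lemma~\ref{lem:left}\,(1).

By Proposition~\ref{prop:ideals}, \eqref{eq:claim} applies to every ideal of $\cW$. Taking $a=a_0$ and $b=b_0$, Lemma~\ref{lem:left}\,(2) gives (1) when $y\leq_Lw$. The same statement for $\Lg$, together with \eqref{eq:dual}, gives (1) when $y\leq_Rw$. The general case follows.

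For (2), the right side of \eqref{eq:claim} does not involve $b$, so we may replace $b$ by $b_0$ without changing the annihilator. Since $w^{-1}$ is longest in $W^aw^{-1}$, the claim for $\Lg$ then allows us to replace $a$ by $a_0$.
\end{proof}

\section{Restriction to Levi subalgebras}\label{sec:Levi}

Let $\lv\subsetneq\g$ be a standard Levi subalgebra, with Weyl group $W_\lv$, simple factors $\lv_i$, and center $\z$ of dimension $d\geq1$. Let $\pi_\z$ be the Heisenberg VOA of $\z$. The Miura map factors through an embedding of graded vertex algebras \cite{FF,Ge}
\[
\cW\subset\cW_\lv:=\Bigl(\bigotimes_i\cW^{k_i}(\lv_i)\Bigr)\otimes\pi_\z ,
\]
which induces the inclusion $\C[\h]^W\subset\C[\h]^{W_\lv}$ on $C_2$-algebras. The shifted level of $\lv_i$ is $p/q$ if $\lv_i$ contains a long root of $\g$, and is $rp/q$ otherwise. These levels again satisfy \eqref{eq:level}. So the unique simple quotient of $\cW_\lv$ is $B=B'\otimes\pi_\z$, where $B'$ is a tensor product of minimal models. Let $U_\lv$ be the image of $\cW$ in $B$.

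Choose $\zeta\in\z$ whose stabilizer in $W$ is exactly $W_\lv$. The assignment $x\mapsto x+(\zeta,x)\mathbf 1$, $x\in\z$, defines a vertex algebra automorphism $\tau_\zeta$ of $\pi_\z$, and hence of $\cW_\lv$ and of $B$. It does not preserve the grading. We use a subscript $>n$ for the sum of the weight spaces of weight greater than $n$.

\begin{Lemma}\label{lem:dense}
For all $n$, we have $\tau_\zeta(\cW)+(\cW_\lv)_{>n}=\cW_\lv$.
\end{Lemma}
\begin{proof}
Put $S=\tau_\zeta(\cW)$ and $N=(\cW_\lv)_{>n}$. Let $F^j$ be Li's filtration of $\cW_\lv$, spanned by the vectors
\begin{equation}\label{eq:Li}
u^1_{(-n_1-1)}\cdots u^l_{(-n_l-1)}\mathbf 1,\qquad n_i\geq0,\quad \textstyle\sum_i n_i\geq j .
\end{equation}
Then $F^1=C_2(\cW_\lv)$ and $(F^i)_{(-l-1)}F^j\subseteq F^{i+j+l}$ for $l\geq0$ \cite{Li-ab}. Also $F^{n+1}\subseteq N$.

On $C_2$-algebras, $\tau_\zeta|_\cW$ is the map $\C[\h]^W\to\C[\h]^{W_\lv}$, $f\mapsto f(\zeta+\cdot\,)$. The quotient map $\h/W_\lv\to\h/W$ is \'etale at $\zeta$, so this is surjective modulo polynomials of degree greater than $n$. That is, $S+F^1+N=\cW_\lv$. In \eqref{eq:Li}, replace each $u^i$ by an element of $S$ congruent to it modulo $F^1+N$. A negative product with one factor in $N$ lies in $N$, so we get $F^j\subseteq S+F^{j+1}+N$. Induction on $j$ completes the proof.
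\end{proof}

\begin{Proposition}\label{prop:Levi}
If a quotient $\cW/J$ is not $C_2$-cofinite, then it surjects onto $U_\lv$ for some $\lv\subsetneq\g$.
\end{Proposition}
\begin{proof}
The image of $J$ in $\C[\h]^W$ vanishes at some $\zeta\neq0$. After conjugating, we may assume that $\zeta\in\z$ has stabilizer $W_\lv$ for a proper standard Levi subalgebra $\lv$. The weight zero component of $\tau_\zeta(u)$ is the value at $\zeta$ of the image of $u$ in $\C[\h]^W$. Hence
\[
\overline J=\bigcap_n\bigl(\tau_\zeta(J)+(\cW_\lv)_{>n}\bigr)
\]
is contained in $(\cW_\lv)_{>0}$. An $l$-th product with one factor of weight greater than $n$ has weight greater than $n-l-1$. So Lemma~\ref{lem:dense} shows that $\overline J$ is an ideal of $\cW_\lv$. It is proper, and therefore lies in the unique maximal ideal. That ideal is $\tau_\zeta$-stable, so it contains $J$.
\end{proof}

For a module $X$, write $\chi_X(t)=\tr_Xe^{-tL_0}$, $t>0$.

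\begin{Proposition}\label{prop:growth}
There are constants $\beta$ and $C$ such that
\[
\chi_{U_\lv}(t)\leq C\,t^{d/2}e^{\beta/t}\quad\text{for small }t,\qquad\liminf_{t\to0}\,t\log\chi_{U_\lv}(t)\geq\beta .
\]
\end{Proposition}
\begin{proof}
The VOA $B'$ is rational and $C_2$-cofinite \cite{Ar-C2,Ar-rat}. By modular invariance \cite{Zhu}, $\chi_{B'}(t)\sim C'e^{\beta'/t}$ as $t\to0$, for some $\beta'$ and some $C'>0$. Also $\chi_{\pi_\z}(t)\sim(t/2\pi)^{d/2}e^{d\pi^2/6t}$. Since $U_\lv\subseteq B$, the upper bound holds with $\beta=\beta'+d\pi^2/6$.

By \cite{GN}, there is a finite set $G'\subset B'$ of homogeneous vectors of positive weight such that $B'$ has a basis consisting of monomials $g^1_{(-n_1)}\cdots g^l_{(-n_l)}\mathbf 1$, with $g^i\in G'$ and $n_1>\dots>n_l>0$. Such a monomial of weight $n$ has $l\leq\sqrt{2n}$ factors. Let $G$ be the union of $G'$ and a basis of $\z$. Multiplying by Heisenberg monomials gives a basis $\mathcal B$ of $B$.

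By Lemma~\ref{lem:dense}, for each $g\in G$ there is $\tilde g\in U_\lv$ such that $\tau_\zeta(\tilde g)-g\in B_{>\wt g}$. Choose $D$ so that all components of each $\tilde g$ have weight at most $\wt g+D$. For a monomial $v\in\mathcal B$ with $l(v)$ factors, let $\tilde v\in U_\lv$ be the same monomial in the $\tilde g$. Then $\tau_\zeta(\tilde v)-v\in B_{>\wt v}$, so the vectors $\tilde v$ are linearly independent. The components of $\tilde v$ have weight at most $\wt v+Dl(v)$, and therefore
\[
\chi_{U_\lv}(t)\geq\sum_{v\in\mathcal B}e^{-t(\wt v+Dl(v))}.
\]
Given $\varepsilon>0$, choose $D_\varepsilon$ with $D\sqrt{2n}\leq\varepsilon n+D_\varepsilon$ for all $n$. Then
\[
\chi_{U_\lv}(t)\geq e^{-tD_\varepsilon}\,\chi_{B'}\bigl((1+\varepsilon)t\bigr)\prod_{n\geq1}\bigl(1-e^{-t(n+D)}\bigr)^{-d}.
\]
The logarithm of the product is asymptotic to $d\pi^2/6t$. Letting $\varepsilon\to0$ gives the lower bound.
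\end{proof}

\section{The $C_2$-cofinite quotients}\label{sec:main}

\begin{Definition}
Let $\cF$ be the set of $w\in W_a$ such that $\{y\mid y\leq_{LR}w\}$ is finite.
\end{Definition}

Lusztig \cite{Lu} constructed a bijection $\mathbf c\mapsto\mathbb O_{\mathbf c}$ from two-sided cells of $W_a$ to nilpotent orbits in $\Lg$, and proved that $\mathbf c$ is finite if and only if $\mathbb O_{\mathbf c}$ is distinguished. By \cite{Be}, $\mathbf c'\leq_{LR}\mathbf c$ if and only if $\mathbb O_{\mathbf c}\subseteq\overline{\mathbb O}_{\mathbf c'}$. Thus $\cF$ is a finite set, and it is the union of the cells of the strongly distinguished orbits.

These orbits are the ones in Table~\ref{tab}. In types $A$ and $C$, the subregular orbit of $\Lg$ is not distinguished. For $\Lg=\mathfrak{sp}_{2n}$ or $\mathfrak{so}_{2n}$, a partition with more than two parts is dominated by the non-distinguished partition $(2n-2,1,1)$ or $(2n-3,1,1,1)$, and the only non-distinguished partition with at most two parts is $(n,n)$. The exceptional cases are read from the closure diagrams in \cite[Chapter~13]{Ca}.

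\begin{Lemma}\label{lem:Poisson}
Let $X$ be a non-zero $\cW$-module of finite length whose composition factors are among the $\bL_w$, $w\in\cF$. Then there is a real number $\omega$ such that
\[
\limsup_{t\to0}\,t\log\chi_X(t)\leq\omega,\qquad\limsup_{t\to0}\,e^{-\omega/t}\chi_X(t)>0 .
\]
\end{Lemma}
\begin{proof}
By \eqref{eq:translate}, the functions $n_w$, $w\in\cF$, span a finite-dimensional space which is stable under left translation by $W_a$. So for $w\in\cF$ and $\sigma\in W$, the function $\nu\mapsto n_w(t_\nu\sigma)$ on $Q^\vee$ is a finite sum of products of polynomials and exponentials. By \eqref{eq:Verma} and the exactness of $H$, the function $e^{tc/24}\chi_X(t)$ is therefore $\eta(it/2\pi)^{-\ell}$ times a finite sum of series
\[
\Theta(t)=\sum_{x\in x_0+pQ^\vee}F(x)\,e^{(\lambda,x)-t(x,x)/2\kappa},
\]
where $F$ is a polynomial, $x_0\in\h_{\mathbb R}$, and $\lambda\in\h$. Poisson summation gives
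\[
\Theta(t)=t^{-\ell/2}\sum_{\xi\in\frac1pP}F_\xi(1/t)\,e^{\kappa(\lambda+2\pi i\xi,\,\lambda+2\pi i\xi)/2t},
\]
where the $F_\xi$ are polynomials of bounded degree whose coefficients grow polynomially in $\xi$. On the other hand,
\[
\eta(it/2\pi)^{-\ell}=(t/2\pi)^{\ell/2}\,e^{\ell\pi^2/6t}\prod_{n\geq1}\bigl(1-e^{-4\pi^2n/t}\bigr)^{-\ell}.
\]
The powers $t^{\pm\ell/2}$ cancel. Collecting terms, we obtain an absolutely convergent expansion
\[
e^{tc/24}\chi_X(t)=\sum_jR_j(1/t)\,e^{\omega_j/t}
\]
with non-zero polynomials $R_j$ and distinct $\omega_j\in\C$, only finitely many of which have real part above any given bound. The sum is not empty because $X\neq0$. Let $\omega$ be the largest real part, and let $N\geq0$ be the largest degree of an $R_j$ with $\operatorname{Re}\omega_j=\omega$. The terms with smaller real part have an exponentially smaller sum, so
\[
\chi_X(t)=t^{-N}e^{\omega/t}\bigl(g(1/t)+o(1)\bigr),
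\]
where $g(s)$ is a non-zero finite linear combination of functions $e^{i\theta s}$, $\theta\in\mathbb R$. Such a function is bounded and does not tend to $0$ as $s\to\infty$.
\end{proof}

We now have both halves of the classification.

\begin{Theorem}\label{thm:main}
Let $k$ satisfy \eqref{eq:level}. A quotient of $\cW^k(\g)$ is $C_2$-cofinite if and only if all of its composition factors are among the $\bL_w$, $w\in\cF$. There is a smallest ideal $\cJ$ such that
\[
\cM_{p,q}(\g):=\cW^k(\g)/\cJ
\]
is $C_2$-cofinite, and this quotient has finite length.
\end{Theorem}
\begin{proof}
Suppose $\cW/J$ is $C_2$-cofinite and has $\bL_w$ as a composition factor. Then $J$ annihilates $\bL_w$, so by Theorem~\ref{thm:ann}\,(1) it annihilates $\bL_y$ for all $y\leq_{LR}w$. These modules are distinct by Lemma~\ref{lem:distinct}, and a $C_2$-cofinite VOA has finitely many simple modules. Hence $w\in\cF$.

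Conversely, suppose all composition factors of $\cW/J$ are indexed by $\cF$. Then $\cW/J$ has finite length, since $\cF$ is finite and multiplicities are finite. If it is not $C_2$-cofinite, then it surjects onto some $U_\lv$ by Proposition~\ref{prop:Levi}. So both Lemma~\ref{lem:Poisson} and Proposition~\ref{prop:growth} apply to $U_\lv$. The upper bound in the proposition gives $e^{-\beta/t}\chi_{U_\lv}(t)\to0$, because $d\geq1$. Comparing with the second inequality of the lemma, we get $\omega<\beta$. But the lower bound in the proposition and the first inequality of the lemma give $\omega\geq\beta$. This contradiction shows that $\cW/J$ is $C_2$-cofinite.

Finally, let $I$ be the sum of the images of all maps $\sP_w\to V^k$ with $w\notin\cF$. It is the smallest ideal whose quotient has all composition factors indexed by $\cF$. By Proposition~\ref{prop:ideals}, $\cJ=H(I)$ has the required property.
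\end{proof}

From now on we write $\cM=\cM_{p,q}(\g)$.

\begin{Corollary}\label{cor:Serre}
An extension of two $\cM$-modules in the category of $\cW$-modules is an $\cM$-module.
\end{Corollary}
\begin{proof}
Let $\cJ^2$ be the ideal spanned by all $u_{(n)}v$ with $u,v\in\cJ$. Its image in $\C[\h]^W$ contains the square of the image of $\cJ$, so $\cW/\cJ^2$ is $C_2$-cofinite. Therefore $\cJ^2=\cJ$. By the iterate formula, $\cJ^2$ annihilates any extension of two modules annihilated by $\cJ$.
\end{proof}

\section{Simple modules and logarithmic modules}\label{sec:log}

It remains to show that $\cM$ is as large as Theorem~\ref{thm:main} permits. By Fiebig's theorem \cite{Fi}, $\cO_0$ is equivalent to the regular integral block of $\gh$ at level $0$, compatibly with the labelling by $W_a$. Translation through the walls \cite[Section~2.5]{Fi} therefore gives self-adjoint endofunctors $\Theta_s$ of the category of finitely generated projective objects of $\cO_0$, one for each simple reflection $s$. On classes of Verma flags, $\Theta_s$ is right multiplication by $1+s$. In particular, $\Theta_s\sP_w$ is a direct sum of modules $\sP_z$ with $z\geq_Rw$.

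Let $\mathcal A\subset W_a$ be closed under going down in $\leq_R$. For a projective object $\sP$, let $\overline{\sP}$ be its largest quotient with composition factors indexed by $\mathcal A$. Then $\Hom(\sP',\overline\sP)$ is the quotient of $\Hom(\sP',\sP)$ by the maps that factor through direct sums of the $\sP_z$, $z\notin\mathcal A$. Each $\Theta_s$ preserves this ideal of maps, so the adjunction descends:
\begin{equation}\label{eq:adj}
\Hom\bigl(\sP',\overline{\Theta_s\sP}\bigr)\cong\Hom\bigl(\Theta_s\sP',\overline{\sP}\bigr).
\end{equation}
The next proof adapts the construction of Duflo involutions in \cite{MM}.

\begin{Theorem}\label{thm:length}
Every two-sided cell in $\cF$ contains an element $z$ such that $\bL_z$ is a composition factor of $\cM$. Thus $\cM$ has length at least $m$, and it is simple if and only if $\g$ has type $A$ or $C$.
\end{Theorem}
\begin{proof}
By \cite{LX}, the cell contains an element $w$ which is shortest in $Ww$. Take $\mathcal A=\{y\mid y\leq_Rw\}$. This is a subset of $\cF$, and all of its elements $y$ are shortest in $Wy$. So $\overline\sP_e$ is a quotient of $\sP_e=M_e$ with no composition factor $L_{s_i}$, $i\neq0$, and hence it is a quotient of $V^k$. By Theorem~\ref{thm:main}, $H(\overline\sP_e)$ is a quotient of $\cM$.

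Let $\Theta$ be the composition of the $\Theta_s$ along a reduced word for $w$, and let $\Theta^*$ be the reverse composition. Then $\sP_w$ is a direct summand of $\Theta\sP_e$, and $w\in\mathcal A$. So by \eqref{eq:adj},
\[
\Hom\bigl(\Theta^*\sP_w,\overline\sP_e\bigr)\cong\Hom\bigl(\sP_w,\overline{\Theta\sP_e}\bigr)\neq0 .
\]
Hence $\overline\sP_e$ has a composition factor $L_z$ with $z\geq_Rw$. Also $z\in\mathcal A$, so $z$ lies in the cell of $w$. If $m=1$, then $\cF=\{e\}$, and $\cM$ is simple because $[\cW:\bL_e]=1$.
\end{proof}

\begin{Corollary}\label{cor:Kac}
For $a$, $b$, $w$ as in \eqref{eq:Kac}, $\bL(p(wa-b))$ is an $\cM$-module if and only if $w\in\cF$.
\end{Corollary}
\begin{proof}
By Theorem~\ref{thm:ann}\,(2), it is enough to consider $\bL_w$. If $w\in\cF$, then $\bL_w$ has the same annihilator as a composition factor of $\cM$, by Theorems \ref{thm:ann}\,(1) and~\ref{thm:length}. Conversely, if $\bL_w$ is an $\cM$-module, then so is $\bL_y$ for all $y\leq_{LR}w$, and there can be only finitely many such $y$.
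\end{proof}

\begin{Theorem}\label{thm:log}
There is an $\cM$-module of finite length on which $L_0$ has a Jordan block of size at least $m$.
\end{Theorem}
\begin{proof}
Put $j=m-1$. The weighted Dynkin diagram of the last orbit in each row of Table~\ref{tab} has exactly $j$ zeros, no two of them adjacent \cite[Chapter~13]{Ca}. Let $w$ be the product of the corresponding commuting simple reflections of $W$. The orbit is even, so it is the Richardson orbit of the Levi subalgebra given by these zeros. Under Lusztig's bijection, the cell of the longest element of a parabolic subgroup of $W$ corresponds to the Richardson orbit \cite{Lu,LS}. Hence $w\in\cF$.

Let $N$ be the nilpotent part of the Casimir operator of $\gh$, a natural endomorphism of the identity functor of $\cO_0$. We first show that $N^j\neq0$ on $\sP_w$. Let $T$ be the projective cover of $L(-2)$ in category $\cO$ for $\mathfrak{sl}_2$. It is an extension of $M(-2)$ by $M(0)$, on which the Casimir element of $\mathfrak{sl}_2$ acts with square zero and image $M(-2)\subset M(0)$. Let $E\in\cO_0$ be induced from $T^{\otimes j}$, for the standard parabolic subalgebra of $\gh$ whose Levi factor has the chosen $j$ copies of $\mathfrak{sl}_2$. Here the center of the Levi factor acts by $k\Lambda_0$.

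On $T^{\otimes j}\subset E$, the operator $N$ is a linear combination of the $j$ Casimir elements with positive coefficients. So $N^j$ is a non-zero multiple of their product, and $N^jE$ contains a singular vector of weight $w\cdot k\Lambda_0$. Thus $N^j$ is non-zero on $\Hom(\sP_w,E)$, and by naturality it is non-zero on $\sP_w$.

Now take $\mathcal A=\cF$, and let $\Theta$ be the composition of the $j$ functors $\Theta_s$. Since $C_w=\prod(1+s)$, we have $\Theta\sP_e\cong\sP_w$, $\Theta^*\sP_w\cong\sP_w^{\oplus2^j}$, and $\dim\End(\sP_w)=2^j$. By \eqref{eq:adj},
\[
\dim\Hom\bigl(\sP_w,\overline\sP_w\bigr)=2^j\,[\,\overline\sP_e:L_w].
\]
The left side is non-zero because $w\in\cF$. So the surjection $\End(\sP_w)\to\Hom(\sP_w,\overline\sP_w)$ is an isomorphism, and $N^j\neq0$ on $\overline\sP_w$.

The module $H(\overline\sP_w)$ has finite length, and it is an $\cM$-module by Corollaries \ref{cor:Kac} and~\ref{cor:Serre}. On the Drinfeld--Sokolov complex, $L_0$ differs from the Sugawara operator $L_0$ by a commuting diagonalizable operator. So the nilpotent part of $L_0$ on $H(\overline\sP_w)$ is $H(N)/2\kappa$. Its $j$-th power is non-zero because $H$ is faithful.
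\end{proof}

\begin{Corollary}\label{cor:category}
The category of grading-restricted generalized $\cM$-modules is a Serre subcategory of the corresponding category of $\cW$-modules. It is a finite abelian braided tensor category with enough projective objects, and contragredients make it a ribbon Grothendieck--Verdier category. If $\g$ is not of type $A$ or $C$, then it is logarithmic and is not rigid.
\end{Corollary}
\begin{proof}
The first statement is Corollary~\ref{cor:Serre}. The second follows from $C_2$-cofiniteness by \cite{Hu,ALSW}. For the third, use Theorems \ref{thm:length} and~\ref{thm:log}, and the fact that the unit object of a rigid tensor category is simple when its endomorphisms are scalars \cite[Theorem~4.3.8]{EGNO}.
\end{proof}

\begin{Example}
The maximal ideal of $V^k$ is generated by a singular vector of weight $s_0\cdot k\Lambda_0$ \cite{KW}. So $\cW$ has a quotient $\mathcal K$ with a non-split exact sequence
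\[
0\longrightarrow\bL_{s_0}\longrightarrow\mathcal K\longrightarrow\bL_e\longrightarrow0,
\]
where $\bL_{s_0}$ has lowest conformal weight $(p-h^\vee+1)(q-h+1)$. For $\g=\mathfrak{sl}_2$, $\mathcal K$ is the universal Virasoro VOA. The element $s_0$ lies in the subregular cell, so $\mathcal K$ is $C_2$-cofinite exactly when $\g$ is not of type $A$ or $C$. In types $D$ and $E$, the computation in \cite{BKK} gives $n_{s_0}(t_\nu\sigma)=-\frac12\det(\sigma)|\nu|^2$, and thus
\[
\tr_{\mathcal K}e^{2\pi i\tau(L_0-c/24)}=\frac1{\eta(\tau)^\ell}\sum_{\sigma\in W,\ \nu\in Q}\det(\sigma)\Bigl(1-\frac{|\nu|^2}2\Bigr)e^{\pi i\tau|q\sigma\rho-p\rho+pq\nu|^2/pq}.
\]
\end{Example}

\begin{Example}
The central charge is $0$, and the minimal model is $\C$, for $(p,q)=(h,h+1)$ in types $D$ and $E$ and for $(p,q)=(4,7)$ in type $G_2$. So $\cM_{4,7}(G_2)$ is a logarithmic $C_2$-cofinite VOA of central charge $0$, strongly generated in weights $2$ and $6$. The VOAs $\cM_{2n-2,2n-1}(D_n)$ also have central charge $0$, and have modules with Jordan blocks of size at least $\lfloor n/2\rfloor$.
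\end{Example}

\section{Conclusion and outlook}

We have classified the $C_2$-cofinite quotients of principal $W$-algebras at all minimal model levels. Outside types $A$ and $C$, the largest one is a logarithmic minimal model, and its module category is a finite version of the kind of category proposed in \cite{MS}. In types $A$ and $C$, Theorem~\ref{thm:main} shows that passing to a quotient cannot produce such a model, so an extension like $W_{p,q}$ is needed.

Several questions about $\cM_{p,q}(\g)$ are not answered here. Corollary~\ref{cor:Kac} lists only the simple modules with integral highest weight. We expect further simple modules when a strongly distinguished orbit meets a proper pseudo-Levi subalgebra of full rank, as happens in type $G_2$. Also, Theorem~\ref{thm:log} is only a lower bound. Its proof uses one side of Feigin--Frenkel duality, and using both sides suggests that the largest Jordan blocks have size $2m-1$.

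We have not computed fusion rules. Ostrik and Utiralova \cite{OU} study finite tensor categories attached to distinguished nilpotent orbits and quantum groups at roots of unity. It is natural to expect that the module category of $\cM_{p,q}(\g)$ has $m$ rigid subquotients, each built from two such categories at the roots of unity determined by $p$ and $q$. Establishing this would be a first step toward full conformal field theories based on these VOAs.

\end{document}
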